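\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathrm B}
\renewcommand{\O}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\proet}{\mathrm{pro\acute et}}
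\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\BdR}{\mathrm B_{\mathrm{dR}}}
\newcommand{\uMap}{\underline{\mathrm{Map}}}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A $p$-adic Simpson correspondence in all degrees]{A $p$-adic Simpson correspondence\\ with coefficients in higher Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space over a complete algebraically closed extension of $\Q_p$. We show that the pro-\'etale and the Dolbeault cohomology of $X$ agree with coefficients in any Artin $n$-stack of finite type, for any $n$, naturally in the stack. For $\B\GL_r$ this is Heuer's $p$-adic Simpson correspondence, and for $\B^n\G_a$ it is the Hodge--Tate decomposition. No condition is placed on the singularities or on the homotopy sheaves of the stack. The proof replaces the spectral variety by a constructible homotopy type, and the exponential by parallel transport on the unit disc.
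\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Fix a complete algebraically closed extension $K$ of $\Q_p$. Heuer \cite[Thm.~1.1]{Heu} has identified pro-\'etale vector bundles on a smooth proper rigid space over $K$ with Higgs bundles. In terms of non-abelian cohomology, this is a statement in degree one with coefficients in $\GL_r$. We extend it to all degrees and to arbitrary algebraic coefficients.

Throughout, an \emph{Artin stack} is an Artin $n$-stack for some $n$, in the sense of \cite[\S2.1]{TVe}. Being \emph{of finite type} includes the quasi-compactness of all iterated diagonals. Let $\D$ be the closed unit disc over $K$.

\begin{Theorem}[Theorem~\ref{t:main}]\label{t:intro}
Let $X$ be a smooth proper rigid space over $K$. Choose a $\BdR^+/\xi^2$-lift $\mathbb X$ of $X$ and a path $\gamma$ from $0$ to $1$ in $\D$. Then for every $n$ and every Artin $n$-stack $\cY$ of finite type over $K$, there is an equivalence of $\infty$-groupoids
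\[\mathrm S_{\mathbb X,\gamma}\colon H_{\proet}(X,\cY)\isom H_{\Dol}(X,\cY).\]
It is natural in $\cY$ and in $(X,\mathbb X)$.
\end{Theorem}

A path is an isomorphism between the fibre functors at $0$ and $1$ on finite \'etale covers of $\D$. Paths and lifts always exist (for lifts see \cite[\S2.4]{Heu}). The two sides have the following meaning.

\begin{Definition}
\begin{enumerate}
\item $H_\proet(X,\cY)$ is the space of global sections of the sheafification of $U\mapsto\cY(\wh\O(U))$ on Scholze's pro-\'etale site $X_\proet$.
\item Let $T\to X$ be the vector group dual to $\Omega^1_X(-1)$ and let $\wh T$ be its formal group. Then $H_\Dol(X,\cY)$ is the space of morphisms from the Dolbeault stack $X_\Dol:=\B\wh T$ to $\cY$.
\end{enumerate}
\end{Definition}

For example, a vector bundle on $X_\Dol$ is a Higgs bundle on $X$.

The path refines the choice of an exponential in \cite{Heu}. For $a\in K$, transport the solution $y=1$ of $\log y=at$ from $t=0$ to $t=1$, and call the result $\Exp_\gamma(a)$. Every homomorphic splitting of $\log$ that extends the exponential series arises in this way. For $\cY=\B\GL_r$, our equivalence matches up the same objects as Heuer's $\mathrm S_{\mathbb X,\Exp_\gamma}$ (Proposition~\ref{p:comparison}). We do not claim that $\mathrm S_{\mathbb X,\gamma}$ is determined by $\Exp_\gamma$ for general $\cY$.

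\subsection{$p$-adic non-abelian Hodge theory in higher degree}
Since Theorem~\ref{t:intro} is natural in $\cY$, it respects all cohomology operations between algebraic coefficients, such as cup products and non-abelian boundary maps. Here are three special cases.

\begin{Corollary}\label{c:intro}
The choices $\mathbb X$ and $\gamma$ induce the following.
\begin{enumerate}
\item A symmetric monoidal equivalence between perfect complexes on $X_\proet$ and on $X_\Dol$. It preserves cohomology, and it restricts to an exact tensor equivalence between pro-\'etale vector bundles and Higgs bundles.
\item Let $X\to X_0$ be a morphism to a $K$-scheme of finite type, and let $A$ be a smooth commutative group scheme of finite type over $X_0$. Then higher $A$-gerbes on $X_\proet$ and on $X_\Dol$ are equivalent, and
\[H^n_\proet(X,A)\cong H^n_\et(X,A)\oplus\textstyle\bigoplus_{j\geq1}H^{n-j}(X,\Lie A\otimes\Omega^j_X(-j)).\]
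\item For every $\cY$, an equivalence between the derived deformation functors of corresponding points of $H_\proet(X,\cY)$ and $H_\Dol(X,\cY)$.
\end{enumerate}
\end{Corollary}

The theorem also covers coefficients that are neither linear nor commutative. An example is the extension of $\B(A\times A^\vee)$ by $\B^2\G_m$ given by the Poincar\'e biextension of an abelian variety $A$.

\subsection{Comparison to previous results}
The correspondence for vector bundles is due to Faltings \cite{Fal} for curves and to Heuer \cite{Heu} in general. It has been extended to other coefficients in two directions.

The first direction is linear. Heuer--Werner--Zhang \cite{HWZ} treat torsors under linear algebraic groups by a Tannakian argument. Perfect complexes are studied by Ansch\"utz--Heuer--Le Bras \cite{AHL} and by Bhatt--Zhang through the Simpson gerbe; see \cite[\S4]{Bha} and \cite[\S5.2]{Heu}. We therefore do not claim Corollary~\ref{c:intro}(1) as new.

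The second direction is commutative. Torsors under commutative locally $p$-divisible rigid groups are treated in \cite{HWZ}. Gerth \cite{Ger} proves a decomposition as in Corollary~\ref{c:intro}(2) for these groups, and for a class of families of them. He suggests that it should come from a Simpson correspondence for $n$-gerbes. Theorem~\ref{t:intro} provides such a correspondence for algebraic coefficients.

These methods do not reach a general Artin $n$-stack. Its higher homotopy sheaves need not be flat or representable, so that there is no Postnikov tower of Artin stacks, and it is not determined by its quasi-coherent sheaves. In Simpson's higher non-abelian Hodge theory over $\mathbb C$ \cite{Sim}, from which we take the definition of $H_\Dol$, one usually asks that $\pi_1$ be affine and that the higher homotopy sheaves be unipotent. We need no such condition.

We do not address singular $X$, for which see Cai--Liu \cite{CL}, nor non-algebraic coefficients. For arbitrary rigid analytic stacks the theorem would be false, already for $\B\G_a^+$ \cite[\S1.2]{HWZ}.

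\subsection{Strategy}
Choose a lattice $T_0\subseteq T$ and put $T_m=p^mT_0$. The Higgs--Tate torsor $L$ of Abbes--Gros \cite{AGT} defines a tower of $T_m$-gerbes $\cX_m$ over $X$. This is an elementary form of the Hodge--Tate stack of \cite{AHL,Bha,RC2}. In \S\ref{s:local} we prove by a Newton iteration that
\[H_\proet(X,\cY)=\varinjlim\Map(\cX_m,\cY),\qquad H_\Dol(X,\cY)=\varinjlim\Map(\B T_m,\cY).\]

The main step is in \S\ref{s:hulls}. We show that any map from such a gerbe to $\cY$ factors, uniquely in the limit, through a stack $\cH\to\B T_0$ whose fibre is a Zariski-constructible family of finite homotopy types. For $\cY=\B\GL_r$, one can take this fibre to be the classifying stack of $\mu_{p^m}$ on the spectral variety. In general we build $\cH$ by obstruction theory. The finiteness comes from a rigidity property in the spirit of Suslin and Gabber: although the higher homotopy sheaves of an Artin stack are not representable, their torsion and cotorsion are constructible.

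It then suffices to compare maps into $\cH$. Scaling $L$ by $t\in\D$ interpolates between the two towers. In \S\ref{s:transport} we use properness to transport maps into $\cH$ from $t=0$ to $t=1$. The idea of playing a connected parameter space against constructible cohomology comes from \cite[\S2.6]{Heu} and \cite{HX}, where it is applied to the spectral variety.

\section{Non-linear decompletion}\label{s:local}

\subsection{Setup}
We assume that $X$ is connected of dimension $d$. A \emph{space} is an $\infty$-groupoid. All our sheaves of spaces are truncated. Hence equivalences can be checked on stalks, and totalisations commute with the filtered colimits that occur.

We use the big \'etale site of strongly noetherian affinoid adic spaces over $K$, with a cardinality bound. A geometric point of $W$ is a map $w\colon\Spa(C,C^+)\to W$ with $C$ complete and algebraically closed. A sheaf $\cF$ has a stalk $\cF_w$, which maps to $\cF(w):=\cF(\Spa(C,C^+))$. We identify an Artin stack $\cY$ of finite type with the sheafification of $W\mapsto\cY(\O(W))$. Its stalk is $\cY(\O_w)$, and the ring $\O_w$ is strictly henselian.

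By Pridham \cite[Thm.~4.7]{Pri}, $\cY$ is presented by a simplicial affine scheme $Y$ of finite type which is $r$-coskeletal for some $r$, and whose horn maps $Y_k\to\mathrm{Hom}(\Lambda^k_i,Y)$ are smooth and surjective. For strictly henselian $A$, the Kan complex $Y(A)$ models $\cY(A)$.

Let $A^\bullet$ be a cosimplicial $K$-algebra with strictly henselian terms. Its matching maps are surjective, so $Y(A^\bullet)$ is Reedy fibrant by Hensel's Lemma. Thus $\Tot\cY(A^\bullet)$ is the Kan complex
\begin{equation}\label{eq:tot}
[j]\mapsto\mathrm{Hom}(\Spec A^\bullet,Y^{\Delta^j}).
\end{equation}

\subsection{A Newton lemma}
Fix $j\geq0$ and write $Y'\to Y''$ for $Y^{\Delta^j}\to Y^{\partial\Delta^j}$. This is a map of $r$-coskeletal simplicial affine schemes of finite type, and its relative horn maps are smooth.

\begin{Lemma}\label{l:square-zero}
Let $R$ be a $K$-algebra, $D^\bullet$ a cosimplicial $R$-algebra and $J^\bullet$ an acyclic square-zero ideal. Assume that every $R$-submodule of $J^k$ is an ideal of $D^k$. Then $\Spec D/J\to\Spec D$ has the left lifting property with respect to $Y'\to Y''$.
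\end{Lemma}
\begin{proof}
The canonical truncations of the normalised complex of $J$ give an increasing chain of cosimplicial ideals. In degrees $\leq r$ it reaches $J$ after finitely many steps. We may therefore treat one graded piece at a time, and assume that the normalised complex is $[M=M]$ in degrees $k-1,k$. Then $J$ is the module of $M$-valued functions on $\Delta^k$ that vanish on $\Lambda:=\Lambda^k_0$.

Let $F$ be the quotient of $D^k$ by the kernel of the evaluation $J^k\to M$ at the top simplex, and let $\bar F=F/M$. The map $D^k\to F$ is adjoint to a map $D^\bullet\to F^{\Delta^k}$. This identifies $J$ with the kernel of the surjection
\[F^{\Delta^k}\to F^\Lambda\times_{\bar F^\Lambda}\bar F^{\Delta^k},\]
so $D\to D/J$ is a pullback of this surjection. It remains to lift an $\bar F$-point of $Y'_k$ to $F$ with prescribed image under the relative horn map. This is possible by smoothness.
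\end{proof}

By a Banach algebra we mean $A=A^\circ[\frac1p]$ for a given $p$-complete flat $\O_K$-algebra $A^\circ$, with the norm defined by $A^\circ$. Morphisms preserve these lattices. For a sequence of integers $N_\bullet$, we call a complex \emph{$N_\bullet$-acyclic} if its $k$-th cohomology is killed by $p^{N_k}$ for each $k$.

Fix affine coordinates on $Y'_k$ and $Y''_k$ for $k\leq r$. Let $D^\bullet$ be a cosimplicial Banach algebra over a Banach algebra $R$, and let $I^\bullet$ be a closed ideal. Suppose given $v\colon\Spec D\to Y''$ and a map $u\colon\Spec D/I\to Y'$ over $v$. An \emph{approximate lift} is a tuple $c$ of elements of the $D^k$, $k\leq r$, that lifts the coordinates of $u$. It defines an extension of $u$ over $v$ if and only if finitely many equations hold: those of the $Y'_k$, the compatibility with $v$, and the compatibility with the simplicial operators. The values of these equations lie in $I$. Let $\epsilon(c)$ be the largest of their norms.

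\begin{Lemma}\label{l:newton}
For all $M>0$ and $N_\bullet$ there is $\delta>0$, independent of $R,D,I,u,v$, with the following property. Assume that $I\cap D^\circ$ is $N_\bullet$-acyclic, and that there is an approximate lift with $|c|\leq M$, $\epsilon(c)\leq\delta$ and $\dist(c,R)\leq\delta$. Then $u$ extends to $\Spec D$ over $v$.
\end{Lemma}
\begin{proof}
We claim that there are $\delta_0>0$ and $\kappa\geq1$ such that any $c$ satisfying the hypotheses for $\delta_0$ can be changed into an approximate lift $c'$ with $|c'-c|\leq\kappa\epsilon(c)$ and $\epsilon(c')\leq\epsilon(c)/2$. The lemma then follows by iteration, with $\delta=\min(\delta_0,M)/\kappa$.

If the claim fails, choose for each $i$ a counterexample $(R_i,D_i,I_i,u_i,v_i,c_i)$ for $\delta_0=1/i$ and $\kappa=i$. Put $\epsilon_i=\epsilon(c_i)>0$. Let $\mathbf R$ be the ring of bounded sequences in $\prod R_i$. Let $\mathbf D$ be the cosimplicial ring of bounded sequences $(x_i)\in\prod D_i$ with $\dist(x_i,R_i)\to0$. Let $J\supseteq J'$ be the ideals of sequences in $\prod I_i$ with $|x_i|=O(\epsilon_i)$, respectively $|x_i|=o(\epsilon_i)$. Both are acyclic, since $N_\bullet$ is independent of $i$.

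Null sequences kill $J/J'$, and every element of $\mathbf D^k$ is the sum of an element of $\mathbf R$ and a null sequence. So Lemma~\ref{l:square-zero} applies to the ideal $J/J'$ of $\mathbf D/J'$. The $v_i$ define a map $\Spec\mathbf D\to Y''$, because their coordinates are within $\epsilon_i$ of fixed polynomials in $c_i$. The $c_i$ define a lift over $\mathbf D/J$. Extending it to $\mathbf D/J'$ gives approximate lifts $c_i'$ with $|c_i'-c_i|=O(\epsilon_i)$ and $\epsilon(c'_i)=o(\epsilon_i)$. This is a contradiction for large $i$.
\end{proof}

\begin{Proposition}\label{p:decompletion}
Let $R_\lambda\to A_\lambda^\bullet\to B_\lambda^\bullet$ be a filtered system of maps of cosimplicial Banach algebras, with $R_\lambda$ constant. Assume:
\begin{enumerate}[(i)]
\item The maps $R_\lambda\to B^k_\lambda$ are isometric.
\item The distance of any element of $A^k_\lambda$ or $B^k_\lambda$ to $R_\mu$ tends to $0$ as $\mu$ grows.
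\item For some $N_\bullet$ and cofinally many $\lambda$, the cone of $A_\lambda^\circ\to B_\lambda^\circ$ is $N_\bullet$-acyclic.
\item The rings $A^k=\varinjlim A_\lambda^k$ and $B^k=\varinjlim B^k_\lambda$ are strictly henselian.
\end{enumerate}
Then $\Tot\cY(A^\bullet)\to\Tot\cY(B^\bullet)$ is an equivalence.
\end{Proposition}
\begin{proof}
Take $v\colon\Spec A\to Y''$ and a map $u\colon\Spec B\to Y'$ over $v$. By \eqref{eq:tot}, we must show that $u$ is homotopic over $Y''$ to a lift of $v$ defined on $\Spec A$. Both maps exist at some stage $\lambda$.

Form $D_\lambda=A_\lambda\times_{B_\lambda}B_\lambda^{\Delta^1}$ using the vertex $0$, so that $D_\lambda^k=A_\lambda^k\times(B_\lambda^k)^{k+1}$. Evaluation at the vertex $1$ is a surjection $D^\circ_\lambda\to B^\circ_\lambda$. Its kernel is a shift of the cone in (iii) up to quasi-isomorphism, because $A^\circ_\lambda\to D^\circ_\lambda$ is a homotopy equivalence. An extension of $u$ to $\Spec D_\lambda$ over $v$ is exactly what we need.

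For each coordinate $b$ of $u$, choose $a\in R_\lambda$ close to $b$, and lift $b$ to $(a,b,\dots,b)$. As $\lambda$ grows, these approximate lifts stay bounded and their distance to $R_\lambda$ tends to $0$. Their errors tend to $0$ as well. This is clear in the $B$-components. In the $A$-component, the value of each equation is close to $R_\lambda$ by (ii), so by (i) we can estimate its norm in $B_\lambda$. Now apply Lemma~\ref{l:newton}.
\end{proof}

\subsection{The Dolbeault side}
A \emph{lattice} is an open subgroup $T_0\subseteq T$ that is locally the $\O^+$-span of a basis. Lattices exist, since $T$ extends to a vector bundle on some formal model. Fix one and put $T_m=p^mT_0$.

Let $w$ be a geometric point of $W\to X$. The spaces $W'\times_XT_m^k$, for \'etale neighbourhoods $W'$ of $w$ and $m\geq0$, are cofinal among the \'etale neighbourhoods of $(w,0)$ in $W\times_XT^k$. Writing $w_k$ for this point, we get for any sheaf $\cF$
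\begin{equation}\label{eq:stalk}
\big(\varinjlim\nolimits_m\uMap_X(\B T_m,\cF)\big)_w=\Tot\cF_{w_\bullet}.
\end{equation}

Let $\cZ\to\B\GL_d$ be the stack of pairs consisting of a vector bundle $V$ of rank $d$ and a map $\B\wh V\to\cY$. We call it the \emph{Higgs stack} of $\cY$. Let $\cZ_X$ be its pullback along $T\colon X\to\B\GL_d$.

\begin{Proposition}\label{p:dolbeault}
The stack $\cZ$ is an Artin stack of finite type, and
\[\varinjlim\nolimits_m\uMap_X(\B T_m,\cY)\isom\uMap_X(\B\wh T,\cY)=\cZ_X.\]
In particular, $H_\Dol(X,\cY)=\varinjlim_m\Map(\B T_m,\cY)$.
\end{Proposition}
\begin{proof}
Consider the cosimplicial group $\Z^{d\bullet}$ of linear forms on the nerve of $\Z^d$. By the dual of d\'ecalage \cite[I.4.3.2.1]{Ill}, its $j$-th divided power is homotopy equivalent to $\wedge^j\Z^d[-j]$. In particular, it is contractible for $j>d$.

Define $\cZ_j$ like $\cZ$, replacing the terms $\wh V^k$ of the nerve by the $j$-th infinitesimal neighbourhoods of $0$ in $V^k$. It is a finite limit of Weil restrictions of $\cY$ along finite locally free thickenings, hence an Artin stack of finite type. By Lemma~\ref{l:square-zero} and \eqref{eq:tot}, the map $\cZ_{j+1}\to\cZ_j$ is an equivalence for $j\geq d$. Thus $\cZ=\cZ_d$. The same tower computes $\uMap_X(\B\wh T,\cY)$, which is therefore $\cZ_X$.

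We check the remaining claim on stalks, using \eqref{eq:stalk}. Let $\lambda$ consist of an integer $m$, an affinoid \'etale neighbourhood of $w$, and a ring of definition $R_\lambda^\circ$ of it. Let $\underline x$ be linear coordinates on $T^k$. Let $A_\lambda^{k,\circ}$ be the $p$-completed divided power algebra over $R_\lambda^\circ$ on $p^{-m}\underline x$, and let $B_\lambda^{k,\circ}$ be its quotient by the terms of degree $>d$. The $A^k_\lambda$ are interleaved with Tate algebras, so their colimit is $\O_{w_k}$. The maps $A^\circ_\lambda\to B^\circ_\lambda$ have contractible kernel. Hence Proposition~\ref{p:decompletion} applies.
\end{proof}

\subsection{The pro-\'etale side}
The lift $\mathbb X$ defines a $T$-torsor $L$ on $X_\proet$, the Higgs--Tate torsor \cite[Def.~2.12]{Heu}. We use two of its properties. First, it is functorial in $(X,\mathbb X)$ \cite[Lemma~2.13]{Heu}. Second, let $U\subseteq X$ have a toric chart, with tower $U_\infty=\varprojlim U_m$ and Galois group $\Gamma\cong\Z_p^d$. Then $L$ has a section over $U_\infty$ whose cocycle is a homomorphism $\rho\colon\Gamma\to T(U)$ sending a basis to a basis \cite[Lemma~2.16]{Heu}.

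The sheaf $T/T_m$ on $X_\proet$ comes from $X_\et$, and so does its torsor $L/T_m$ \cite[Lemma~4.2, Cor.~3.17]{Sch}. We extend this torsor to the big site by pushout.

\begin{Definition}
Let $\cX_m:=[(L/T_m)/T]$. This is a $T_m$-gerbe over $X$. As a pro-object, the tower $(\cX_m)_m$ does not depend on the lattice.
\end{Definition}

The gerbe $\cX_m$ is the realisation of a simplicial smooth rigid space. So $\Map(\cX_m,\cY)$ is unchanged if we add the sousperfectoid affinoids to our site, and we can evaluate its elements on perfectoid objects of $X_\proet$. The equivariant map $L\to L/T_m$ is a section of $\cX_m$ over $X_\proet$.

\begin{Theorem}\label{t:local}
Pullback along these sections is an equivalence
\[\varinjlim\nolimits_m\Map(\cX_m,\cY)\isom H_\proet(X,\cY).\]
\end{Theorem}
\begin{proof}
Let $\cG'$ and $\cG$ be the \'etale and the pro-\'etale sheafification of $\cY(\wh\O)$ on the affinoid perfectoid objects of $X_\proet$. We first show that $\cG'=\cG$.

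Let $V=\varprojlim V_i\to U$ be a pro-finite-\'etale cover of such objects, and let $v$ be a geometric point of $V$ over $u$. Let $v_k$ be the diagonal point of the $(k+1)$-fold product of $V$ over $U$. We claim that
\begin{equation}\label{eq:diag}
\cF_u=\Tot\cF_{v_\bullet}\quad\text{for }\cF=\cG\text{ and for }\cF=\cG'.
\end{equation}
The right side is the colimit of the \v Cech totalisations of the covers $V\times_{V_i}U'\to U'$, where $i$ varies and $U'\to V_i$ runs through \'etale neighbourhoods of $v$. This gives the claim for $\cG$. For $\cG'$, apply Proposition~\ref{p:decompletion} with $R_\lambda^\circ=A_\lambda^\circ=\wh\O^+(U')$ and with $B^\circ_\lambda$ the \v Cech complex of $\wh\O^+$. Condition (iii) is almost acyclicity \cite[Lemma~4.10]{Sch}. Condition (ii) holds because a function on the product is approximated by one at some level $i$, and near the diagonal the latter comes from $V_i$.

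Suppose that $\cG'\to\cG$ is $k$-truncated for some $k\geq-1$. Take a map from the sphere $S^k$ to a fibre of $\cG'(U)\to\cG(U)$. Its extensions over the ball form a $(-1)$-truncated \'etale sheaf. After shrinking $U$ around $u$, this sheaf has a section over some cover $V$ as above. Its stalks at all $v_l$ are then contractible, and so is its stalk at $u$ by \eqref{eq:diag}. Hence $\cG'\to\cG$ is $(k-1)$-truncated. By induction, $\cG'=\cG$.

Since $X$ is quasi-compact and quasi-separated, it now suffices to prove the theorem on the stalk at a geometric point $x$ of $X$. Choose a toric chart near $x$ and lift $x$ to $U_\infty$. Take the lattice spanned by $\rho(\Gamma)$. The section of $L$ over $U_\infty$ then trivialises $L/T_m$, hence $\cX_m$, over $U_m$.

Let $\lambda=(m,V)$, where $V\to U_m$ is a neighbourhood of $x$ that is a composition of rational and finite \'etale maps. Put $V_\infty=V\times_{U_m}U_\infty$. Over $V$, the map in the theorem is induced by the map of nerves
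\[V_\infty\times(p^m\Gamma)^\bullet\to V\times_XT_m^\bullet\]
given by $\rho$. Put $R^\circ_\lambda=\O^+(V)$ and $B_\lambda^{k,\circ}=C_{\mathrm{cts}}((p^m\Gamma)^k,\wh\O^+(V_\infty))$. Let $A_\lambda^{k,\circ}$ be the completed divided power algebra over $R^\circ_\lambda$ on $p^{1-m}\underline x$. The colimits $A^k$ and $B^k$ are the strict local rings at $(x,0)$ of $T^k$ and of $U_\infty\times\Gamma^k$. As $\cG'=\cG$, the map on stalks is $\Tot\cY(A^\bullet)\to\Tot\cY(B^\bullet)$.

Conditions (i), (ii) and (iv) of Proposition~\ref{p:decompletion} are clear. For (iii), factor the map as
\[A^\circ_\lambda\to C_{\mathrm{cts}}((p^m\Gamma)^\bullet,R^\circ_\lambda)\to C_{\mathrm{cts}}((p^m\Gamma)^\bullet,R')\to B^\circ_\lambda,\]
where $R'$ is the completed base change of $R_\lambda^\circ$ to the integral perfectoid torus. On $H^j$, the first map is multiplication by $p^j$ on $\wedge^j(R_\lambda^\circ)^d$. Indeed, the K\"unneth formula reduces this to $d=1$, where there is cohomology only in degrees $0$ and $1$. The second map has a complement given by non-trivial characters of finite order, whose cohomology is killed by $p$. The third is injective with cokernel killed by $p$ for cofinally many $\lambda$, by \cite[Lemma~4.5]{Sch}. This proves (iii).
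\end{proof}

\section{Constructible hulls}\label{s:hulls}

\subsection{Rigidity of roots}\label{s:rigidity}
In this subsection, $\cZ\to\cZ_0$ is any morphism of Artin stacks of finite type. Let $\mathbb L$ be its cotangent complex. For $k\geq1$, let $\pi_k$ be the homotopy sheaves of its fibres, which are sheaves on $\cZ$.

Let $z\in\cZ(C)$ with $C$ an algebraically closed field. By To\"en \cite[Cor.~2.9]{Toe}, the $\pi_k$ are algebraic groups over $C$. (They are smooth in characteristic $0$, so the flat and the \'etale topology give the same sheaves.) The group $\pi_1$ acts algebraically on the homotopy groups of the relative tangent space,
\[E_j:=\mathrm{Ext}^{-j}(z^*\mathbb L,C),\qquad j\geq0.\]
We call $g\in\pi_1(C)$ \emph{neutral} if it acts trivially on all $E_j$. The neutral elements form a closed normal subgroup $G_z$. Since $E_k=\Lie\pi_k$, this subgroup acts trivially on the identity component of each $\pi_k$. In particular, $G_z^0$ is commutative, hence divisible.

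\begin{Lemma}\label{l:rigidity}
Let $A$ be strictly henselian, $A\to C$ a local homomorphism to an algebraically closed field, $z\in\cZ(A)$ and $N\geq1$. Call $g\in\pi_1(A)$ neutral if its image $\bar g\in\pi_1(C)$ is.
\begin{enumerate}
\item For $u\in\pi_1(A)$, the neutral $N$-th roots of $u$ map bijectively to those of $\bar u$.
\item For neutral $g$ and $k\geq2$, the kernel and cokernel of $\phi_g:=1+g+\dots+g^{N-1}$ on $\pi_k(A)$ map isomorphically to those on $\pi_k(C)$.
\item Let $g$ be a section of $\pi_1$ over a scheme such that $g^N$ is neutral at all points. Then the locus where $g$ is neutral is open.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\Omega\to\cZ$ be the relative loop group. It is the truncation of the derived loop group, whose relative cotangent complex is the pullback of $\mathbb L[1]$. Up to translation, the derivative of $[N]\colon\Omega\to\Omega$ at $g$ is $\phi_g$. Let $\Omega'\subseteq\Omega$ be the locus where $\phi_g$ is invertible on all $E_j$. Equivalently, the cone of the derivative has no homology in degrees $\leq1$ at these points. Hence $\Omega'$ is open and $[N]$ is \'etale on it. It contains the neutral points. Conversely, if $g\in\Omega'$ and $g^N$ is neutral, then $g$ is neutral because $g^N-1=\phi_g(g-1)$. This proves (3).

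Let $\Phi$ be the fibre of $[N]\colon\Omega'\to\Omega$ over $u$. It is an \'etale stack of finite presentation over $A$. Therefore $\Phi(A)=\Phi(C)$, and this space has finite homotopy sets. Over both $A$ and $C$, the long exact homotopy sequence gives the following:
\begin{itemize}
\item $\pi_0\Phi$ surjects onto the set of $N$-th roots of $u$ that lie in $\Omega'$. The fibre over $g$ is a torsor under $\coker(\phi_g|\pi_2)$.
\item For $k\geq2$ there is an exact sequence
\[0\to\coker(\phi_g|\pi_{k+1})\to\pi_{k-1}(\Phi,g)\to\ker(\phi_g|\pi_k)\to0.\]
\end{itemize}
Taking $u=g=1$ and varying $N$, we see that torsion elements of $\pi_k(C)$ lift to $\pi_k(A)$ for $k\geq2$. In general, the cokernels over $C$ are finite quotients of commutative algebraic groups, so they are generated by images of torsion elements. The maps on cokernels are thus surjective. Together with $\Phi(A)=\Phi(C)$, this gives (1) and (2).
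\end{proof}

\begin{Lemma}\label{l:finiteness}
\begin{enumerate}
\item The sheaves $\pi_k[N]$ and $\pi_k/N$ for $k\geq2$ are constructible \'etale sheaves on $\cZ$. So is the sheaf $\Lambda_N$ of everywhere neutral $g\in\pi_1$ with $g^N=1$.
\item There is a finite stratification of $\cZ$ such that over each stratum, neutrality is an open and closed condition on torsion sections of $\pi_1$.
\item There is an integer $n_0\geq1$ that kills the component groups of $G_z$ and of all $\pi_k$, at all geometric points $z$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma~\ref{l:rigidity}, the sheaves in (1) come from the small \'etale site of any scheme over $\cZ$. They are subquotients of homotopy sheaves of the stack $\Phi$ for $u=1$, which is \'etale of finite type over $\cZ$. Hence they are constructible.

By generic freeness, \cite[Cor.~2.9]{Toe} and noetherian induction, there is a finite stratification over which the $E_j$ form vector bundles and the $\pi_k$ are group spaces of finite type. An automorphism of finite order of a vector bundle is trivial on an open and closed set. This gives (2). Over each stratum the $G_z$ form a closed subgroup of $\pi_1$. The number of components of geometric fibres is bounded in a family of finite type, which gives (3).
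\end{proof}

\subsection{Constructible stacks over $\B T_0$}
We return to the analytic site. A sheaf $\cF$ over $W$ is \emph{\'etale} if it is pulled back from $W_\et$. Equivalently, $\cF_w\to\cF(w)$ is an equivalence for all geometric points $w$ of all $W'\to W$. A morphism of sheaves is \'etale if its base changes to all $W$ are. A \emph{stratification} of $X$ is a finite partition into reduced Zariski locally closed subspaces. A space is \emph{$\pi$-finite} if it is truncated and all its homotopy sets are finite.

\begin{Definition}
A morphism of sheaves over $X$ is \emph{constructible} if it is \'etale and if, over the strata of some stratification of $X$, it is locally constant with $\pi$-finite fibres of finitely many homotopy types. Let $\cE$ be the $\infty$-category of constructible morphisms $\cH\to\B T_0$ whose fibres have solvable fundamental groups.
\end{Definition}

Since $\pi$-finite spaces have finite skeleta, constructible morphisms are stable under composition, base change and diagonals, and $\cE$ has finite limits. For the same reason, a morphism with connected fibres and constructible homotopy sheaves is constructible.

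For the rest of \S\ref{s:hulls}, fix $m$ and a $T_0/T_m$-torsor $P$ on $X$. Put
\[\cX:=[P/T_0]\to\B T_0.\]
This is a $T_m$-gerbe over $X$. Homotopy sheaves of objects under $\cX$ are taken relative to $X$ and based at local sections of $\cX$. They are thus sheaves on $\cX$.

\begin{Lemma}\label{l:bounded}
Let $\cH\in\cE$ and let $\cX\to\cH$ be a morphism over $\B T_0$.
\begin{enumerate}
\item The map $\pi_1\cH\to T_0$ is surjective with constructible kernel. The image of $\cX$ in $\cH$ belongs to $\cE$.
\item Assume that $\cX\to\cH$ is surjective. Let $M$ be an abelian sheaf on $\cH$ such that $\pi_1\cH$ acts trivially on $nM$ for some $n\geq1$. Then each relative cohomology group $H^i(\cH,\cX;M)$ is killed by a positive integer.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $F$ be the fibre of $\cH\to\B T_0$. There is an exact sequence
\[1\to\pi_1F\to\pi_1\cH\to T_0\to\pi_0F.\]
The last map is constant, because $\pi_0F$ is constructible and the geometric fibres of $T_0$ are connected. So the image of $\cX$ has connected fibre over $\B T_0$, with the homotopy sheaves $\pi_kF$.

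(2) The subsheaf $M[n]$ is harmless. We may therefore assume that the action is trivial, so that $M$ comes from $X$. By the universal coefficient spectral sequence, it suffices to show that each relative homology sheaf of $(\cH,\cX)$ over $X$ is killed by a positive integer. On stalks, consider
\[\B T_{m,w}\to\cH_w\to\B T_{0,w}.\]
The group $T_{0,w}$ is torsion-free, so on $H_j$ the composition is multiplication by $p^{mj}$ on $\wedge^j_\Z T_{0,w}$. The second map has a connected $\pi$-finite fibre, taken from a finite list. By the Serre spectral sequence, its kernel and cokernel on $H_j$ are killed by an integer independent of $w$. The same then holds for the first map.
\end{proof}

\subsection{The spectral group}\label{s:spectral}
Let $\cH$ be either $\cX$ or an object of $\cE$. Then $\cH\to\B T_0$ has the unique lifting property for nilpotent thickenings; for $\cX$ this is because $\O^+/p^m$ ignores nilpotents. Now $\B\wh T$ is a sifted colimit of nilpotent thickenings of $X$. So the action of $\B\wh T$ on $\B T_0$ lifts uniquely to a map $\B\wh T\times_X\cH\to\cH$ extending the identity.

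Consequently, every map $\cH\to\cY$ has a canonical lift $\cH\to\cZ_X$ to the Higgs stack, functorially in $\cH$ and $\cY$. This is a version of Rodr\'iguez Camargo's canonical Higgs field \cite{RC1}. For $\cH=\cX$, uniqueness shows that it comes from the action of $\B T_m$ on the gerbe.

Fix a map $\cX\to\cY$ and apply \S\ref{s:rigidity} to $\cZ\to\B\GL_d$. The canonical lift gives sheaves $\pi_k=\pi_k\cZ_X$ on $\cX$ and a homomorphism
\[e\colon T_m\to\pi_1.\]
Any stratification of $\cZ$ induces one of $X$, since two local sections of $\cX$ are locally isomorphic. So the sheaves of Lemma~\ref{l:finiteness}(1) are constructible on $\cX$. We write $G_w$ for the neutral subgroup at a geometric point $w$.

\begin{Lemma}\label{l:central}
\begin{enumerate}
\item Every germ $\alpha\in\pi_{k,w}$, $k\geq1$, is fixed by $e(T_{m',w})$ for some $m'\geq m$.
\item At every geometric point $w$, the map $e$ takes values in $G_w^0$.
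\end{enumerate}
\end{Lemma}
\begin{proof}
(1) By Proposition~\ref{p:dolbeault}, $\alpha$ comes from $\uMap_X(\B T_{m'},\cY)$ for some $m'$. The group stack $\B T_{m'}$ acts on this sheaf. Hence the loops in $e(T_{m'})$ extend to automorphisms of its identity map, and such loops act trivially on homotopy groups.

(2) Over $C$, the map $e$ is a homomorphism of rigid groups. As $\B\wh T$ acts on $\cZ_X$, the loops in $e(\wh T)$ extend to automorphisms of the identity of $\cZ_X$. They therefore act trivially on the tangent space. Thus the representations $T_m\to\GL(E_j)$ have derivative zero. The claim follows since $T_m$ is connected over $C$.
\end{proof}

\begin{Definition}
The \emph{spectral group} $H_\cY\subseteq\pi_1\times T_0$ is the sheaf of pairs $(g,v)$ such that $g^{p^m}=e(p^mv)$ and such that $\bar g\in G_w^0$ at every geometric point $w$.
\end{Definition}

\begin{Proposition}\label{p:spectral}
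$H_\cY$ is a commutative subgroup containing the graph of $e$. The map $H_\cY\to T_0$ is surjective with constructible kernel. For $k\geq2$, the group $H_\cY$ acts trivially on $n_0\pi_k$.
\end{Proposition}
\begin{proof}
The graph of $e$ lies in $H_\cY$ by Lemma~\ref{l:central}(2). Let $(g,v)$ be a germ at $w$ with $g^{p^m}=e(p^mv)$ and $\bar g\in G^0_w$. We claim that it lies in $H_\cY$. By divisibility of $G_w^0$ and Lemma~\ref{l:rigidity}(1), we can write $g=h^{n_0}$ with $h$ neutral at $w$. By Lemma~\ref{l:rigidity}(3), $h$ is neutral near $w$. So $g$ lies in $G^0_{w'}$ for all nearby $w'$, by the choice of $n_0$.

Surjectivity now follows from the divisibility of $G_w^0$ and Lemma~\ref{l:rigidity}(1). The argument above also shows that the kernel is the image of the $n_0$-th power map $\Lambda_{n_0p^m}\to\Lambda_{p^m}$, which is constructible.

Let $(g,v)$ and $(g',v')$ be germs of $H_\cY$, and let $N$ be a large power of $p$. Then $g'$ commutes with $g^N=e(Nv)$ by Lemma~\ref{l:central}(1). So $g$ and $g'gg'^{-1}$ are neutral $N$-th roots of the same element. They agree at $w$ because $G_w^0$ is commutative. By Lemma~\ref{l:rigidity}(1), they are equal. It follows that $H_\cY$ is a commutative subgroup.

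Finally, let $\alpha\in n_0\pi_{k,w}$ and put $\beta=g\alpha-\alpha$. As $\bar\alpha$ lies in the identity component, $\bar\beta=0$. By Lemma~\ref{l:central}(1), we have $\phi_g\beta=g^N\alpha-\alpha=0$ for a large power $N$ of $p$. Hence $\beta=0$ by Lemma~\ref{l:rigidity}(2).
\end{proof}

\subsection{The factorisation theorem}

\begin{Theorem}\label{t:factorisation}
Let $\cY'\to\cY$ be a morphism of Artin stacks of finite type. Let $\cH\in\cE$ be equipped with a map to $\cY$. Then any morphism $\cX\to\cH\times_\cY\cY'$ over $\B T_0$ factors through an object of $\cE$.
\end{Theorem}
\begin{proof}
Let $\cZ'\to\cZ$ be the map of Higgs stacks. By \S\ref{s:spectral}, the given morphism lifts to $\cX\to\cH\times_{\cZ_X}\cZ'_X$, and it suffices to factor this lift.

\emph{Step 1: a common fundamental group.} Put
\[\wt H:=\pi_1\cH\times_{T_0}H_{\cY'}\times_{T_0}H_\cY.\]
By Lemma~\ref{l:bounded}(1) and Proposition~\ref{p:spectral}, it surjects onto $T_0$ with constructible solvable kernel. It has three maps to $\pi_1\cZ_X$, which agree on the diagonal copy of $T_m$. Let $H\subseteq\wt H$ be their equaliser. We claim that $H\to T_0$ is again surjective with constructible kernel.

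Let $h\in\wt H_w$ lie over $v$. The elements $h^{p^mi}\cdot(p^miv)^{-1}$ for $i\in\Z$ lie in the finite kernel, so two of them coincide. Hence some positive power of $h$ lies in $T_m$, and the three images of $h$ are roots of the same element. The third image is neutral. By Lemma~\ref{l:rigidity}(1), the three germs agree as soon as they agree at $w$. Thus $H\to\wt H$ is \'etale.

Over the field $C$ of a geometric point, $\wt H\to T_0$ is a finite \'etale homomorphism of rigid groups, and $\pi_1\cZ_X$ is separated. The three maps agree on the open subgroup $T_m$, hence on the identity component of $\wt H$. This component surjects onto $T_0$. As $H\to T_0$ is \'etale, it is therefore surjective as a map of sheaves.

Sections of $\ker(\wt H\to T_0)$ are killed by some $N$. Choose a stratification on which this kernel and $\Lambda_N$ are locally constant, and on which Lemma~\ref{l:finiteness}(2) holds. On each stratum, the condition that the three images be neutral and equal is open and closed. This proves the claim.

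\emph{Step 2: passing to coverings.} Let $\mathcal B$ be the gerbe obtained from $\cX$ by extending the automorphism groups along $T_m\to H$. For $\cG=\cH,\cZ_X,\cZ'_X$ there are compatible maps $\mathcal B\to\tau_{\leq1}\cG$ under $\cX$. Put $\cG_H:=\cG\times_{\tau_{\leq1}\cG}\mathcal B$. This is connected over $X$, has fundamental group $H$, and has the same higher homotopy sheaves as $\cG$. By Step 1, we have $\cH_H\in\cE$.

Let $\cZ'_H\to\dots\to\cP_1\to\cP_0=\cZ_H$ be the relative Postnikov tower, which is finite. Each $\cP_k\to\cP_{k-1}$ is a $k$-gerbe banded by an abelian sheaf $M_k$ with an action of $H$. For $k\geq2$, this is the $k$-th homotopy sheaf of the fibre of $\cZ'\to\cZ$, while $M_1=\coker(\pi_2\cZ'_X\to\pi_2\cZ_X)$. We note two properties.
\begin{enumerate}[(a)]
\item $M_k$ is an extension of a submodule of $\pi_k\cZ'_X$ (zero for $k=1$) by a quotient of $\pi_{k+1}\cZ_X$. By Proposition~\ref{p:spectral}, $H$ acts trivially on a multiple of either piece.
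\item $M_k[N]$ and $M_k/N$ are constructible for all $N\geq1$. For $k\geq2$ this is Lemma~\ref{l:finiteness}(1) applied to $\cZ'\to\cZ$. For $k=1$, the long exact homotopy sequence gives a finite resolution of $M_1$ by sheaves with this property, and we apply $-\otimes^L\Z/N$.
\end{enumerate}

\emph{Step 3: killing the obstructions.} We construct factorisations
\[\cX\to\cH_k\to\cH_H\times_{\cZ_H}\cP_k\]
with $\cH_k\in\cE$ and $\cX\to\cH_k$ surjective, starting from $\cH_0=\cH_H$. Suppose that $\cH_{k-1}$ is given. The pullback of $\cP_k$ to $\cH_{k-1}$ is a $k$-gerbe trivialised over $\cX$. It has a class
\[o\in H^{k+1}(\cH_{k-1},\cX;M_k),\]
which is the obstruction to extending the trivialisation \cite[\S7.2.2]{Lur}. By (a) and Lemma~\ref{l:bounded}(2), we have $No=0$ for some $N\geq1$. So $o$ is the image of a class $o'\in H^{k+1}(\cH_{k-1},\cX;\mathcal K)$, where $\mathcal K=[M_k\xrightarrow NM_k]$ in degrees $0,1$.

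Represent $o'$ by a section of $\Omega^\infty\mathcal K[k+1]$ over $\cH_{k-1}$, together with a null-homotopy over $\cX$. Let $\cH'\to\cH_{k-1}$ be the sheaf of null-homotopies of this section. By (b), this morphism is constructible, and its fibres have abelian fundamental groups. Thus $\cH'\in\cE$. The gerbe $\cX$ maps to $\cH'$, and $o'$ vanishes in $H^{k+1}(\cH',\cX;\mathcal K)$ by construction. So $o$ vanishes on $(\cH',\cX)$, and the trivialisation extends to $\cH'$. Take for $\cH_k$ the image of $\cX$ in $\cH'$, using Lemma~\ref{l:bounded}(1). For large $k$ we obtain the required factorisation.
\end{proof}

\begin{Corollary}\label{c:hull}
For every Artin stack $\cY$ of finite type, composition is an equivalence
\[\int^{\cH\in\cE}\Map_{\B T_0}(\cX,\cH)\times\Map(\cH,\cY)\isom\Map(\cX,\cY).\]
\end{Corollary}
\begin{proof}
The coend is the colimit of $\Map(\cH,\cY)$ over all $\cX\to\cH$. This colimit is filtered because $\cE$ has finite limits. So both sides commute with finite limits in $\cY$. Theorem~\ref{t:factorisation}, applied to $\cY\to\cY^{\partial\Delta^j}$, now says that our map has the homotopy lifting property for $\partial\Delta^j\subseteq\Delta^j$, for every $j\geq0$.
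\end{proof}

\section{Parallel transport}\label{s:transport}

\subsection{Non-abelian base change over the disc}
Let $\wt\D=\varprojlim\D'$ be a universal pro-finite-\'etale cover of $\D$, with all $\D'$ connected. This is the section in which we use that $X$ is proper.

\begin{Lemma}\label{l:kunneth}
Let $U\subseteq X$ be a smooth connected Zariski locally closed subspace. Any finite \'etale cover $E$ of $U\times\D'$ becomes a pullback from $U$ after enlarging $\D'$. The same holds for finite \'etale groups.
\end{Lemma}
\begin{proof}
By resolution of singularities \cite{Tem}, $U$ is the complement of a normal crossings divisor in a smooth proper space $\bar U$. Fix $b\in\D'(K)$. Let $V\to U\times\D'$ be the component of $\mathrm{Isom}(E_b\times\D',E)$ that contains the identity section over $U\times\{b\}$. By the rigid Abhyankar Lemma \cite[Prop.~4.2.1]{DLLZ}, it extends to a finite Kummer \'etale cover $\bar V\to\bar U\times\D'$.

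The fibres of the proper flat map $\bar V\to\D'$ are Kummer \'etale over $\bar U$. So they are normal, and $V$ is dense in each of them. In the Stein factorisation $\bar V\to\D''\to\D'$, the second map is therefore \'etale, and $V\to\D''$ has connected fibres. The finite \'etale map $V\to U\times\D''$ then has degree one, as we see on the fibre containing the identity section. Hence $E\cong E_b\times\D''$ over $U\times\D''$.
\end{proof}

\begin{Proposition}\label{p:base-change}
Let $(X_i)$ be a stratification of $X$. Let $\cF$ be a sheaf on $(X\times\D)_\et$ that is locally constant on each $X_i\times\D$, with $\pi$-finite stalks whose fundamental groups are solvable. Then for every $b\in\wt\D(K)$, restriction is an equivalence
\[\varinjlim\nolimits_{\D'}\Gamma(X\times\D',\cF)\isom\Gamma(X\times\{b\},\cF).\]
\end{Proposition}
\begin{proof}
After refining, the strata are smooth and connected, and they come from a filtration by closed subspaces.

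We first prove the analogous statement for $R\Gamma$ of an abelian sheaf $\mathcal A$ on some $X\times\D'$ that is finite locally constant on each $X_i\times\D'$. By d\'evissage and Lemma~\ref{l:kunneth}, we may assume that $\mathcal A$ is the pullback of a Zariski-constructible sheaf $A$ on $X$. Proper base change holds for such sheaves \cite[Thm.~3.15]{BH}, so the direct image on $\D'$ is the constant complex $R\Gamma(X,A)$. Connected affinoids are $K(\pi,1)$ \cite{Ach}, so their higher cohomology with constant torsion coefficients vanishes in the colimit. This gives the statement for $\mathcal A$.

Next, let $\cF$ be a sheaf of sets and embed it into $\mathbb F_2[\cF]$. Injectivity follows from the abelian case. A section of $\cF$ over $X\times\{b\}$ extends to a section of $\mathbb F_2[\cF]$ over some $X\times\D'$. The locus where this lies in $\cF$ is non-empty, open and closed in each of the connected spaces $X_i\times\D'$. So it is everything.

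In general, refine the Postnikov tower of $\cF\to\pi_0\cF$ by the derived series of $\pi_1$. Each step is a $k$-gerbe with abelian band, for some $k\geq1$. Take a section of its base over $X\times\D'$, and let $\mathcal A$ be the pullback of the band. The obstruction to lifting the section lies in $H^{k+1}(\mathcal A)$, and the homotopy sets of the space of lifts are the $H^{k-i}(\mathcal A)$. The claim follows by induction from the abelian case.
\end{proof}

\subsection{Scaling the Higgs--Tate torsor}
Since $X$ is quasi-compact, we can enlarge $T_0$ so that $L$ contains a $T_0$-torsor $L_0$. Put $P_m=L_0/T_m$, so that $\cX_m=[P_m/T_0]$. The coordinate $t$ of $\D$ acts on $T_0/T_m$ over $X\times\D$. Pushing out $P_m$ along $t$ gives a tower of gerbes
\[\cX_m^t:=[t_*P_m/T_0]\to X\times\D\]
with maps to $\B T_0$. The fibres at $0$ and $1$ are $\cX^0_m=\B T_m$ and $\cX^1_m=\cX_m$. For $\cH\in\cE$, define a sheaf over $X\times\D$ by
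\[\cF_\cH(W):=\varinjlim\nolimits_m\Map_{\B T_0}(\cX^t_m\times_{X\times\D}W,\cH).\]
This formula remains valid for all quasi-compact and quasi-separated $W$.

\begin{Lemma}\label{l:twist}
The sheaf $\cF_\cH$ is \'etale and satisfies the hypotheses of Proposition~\ref{p:base-change}.
\end{Lemma}
\begin{proof}
Let $F$ be the fibre of $\cH\to\B T_0$. At a geometric point $w$ of any $W$, choose compatible germs of sections of all the $t_*P_m$. As in \eqref{eq:stalk}, we get $\cF_{\cH,w}=\Tot F_{w_\bullet}$. Since $F$ is \'etale, the zero sections give equivalences $F_{w_k}\to F_w$. Hence $\cF_{\cH,w}=F_w$. This is compatible with restriction to $\Spa(C,C^+)$, so $\cF_\cH$ is \'etale with the same stalks as $F$.

Over a stratum $X_i$, the morphism $\cH\to\B T_0$ is classified by a map from $\B T_0$ to a constant sheaf $\coprod\B\mathrm{Aut}(F_0)$, where $F_0$ runs through the fibres. This sheaf is truncated and \'etale. The computation above, applied to it, shows that the induced map from $\cX^t_m$ is constant near $w$ for large $m$. So near $w$ we have $\cF_\cH=\varinjlim\uMap(\cX^t_m,F_0)=F_0$, by the same computation once more.
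\end{proof}

A path $\gamma$ amounts to a pair of points $\tilde0,\tilde1\in\wt\D(K)$ over $0$ and $1$. Applying Proposition~\ref{p:base-change} at both points gives:

\begin{Corollary}\label{c:transport}
The path $\gamma$ induces an equivalence, natural in $\cH\in\cE$,
\[\varinjlim\nolimits_m\Map_{\B T_0}(\cX_m,\cH)\simeq\varinjlim\nolimits_m\Map_{\B T_0}(\B T_m,\cH).\]
\end{Corollary}

\section{The $p$-adic Simpson correspondence}

\subsection{Proof of Main Theorem}

\begin{Theorem}\label{t:main}
Let $X$ be a smooth proper rigid space over $K$ with a $\BdR^+/\xi^2$-lift $\mathbb X$, and let $\gamma$ be a path from $0$ to $1$ in $\D$. Let $\cY$ be an Artin stack of finite type over $K$, or a filtered union of open substacks of this kind. Then there is an equivalence
\[\mathrm S_{\mathbb X,\gamma}\colon H_\proet(X,\cY)\isom H_\Dol(X,\cY)\]
with the following properties.
\begin{enumerate}
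\item It is an equivalence of functors in $\cY$, and it is compatible with the maps from $\Map(X,\cY)$ to either side.
\item It commutes with pullback along morphisms $(X',\mathbb X')\to(X,\mathbb X)$, compatibly with composition.
\end{enumerate}
\end{Theorem}
\begin{proof}
For $\cY$ of finite type, we have
\begin{align*}
H_\proet(X,\cY)&\simeq\int^{\cH\in\cE}\varinjlim\nolimits_m\Map_{\B T_0}(\cX_m,\cH)\times\Map(\cH,\cY)\\
&\simeq\int^{\cH\in\cE}\varinjlim\nolimits_m\Map_{\B T_0}(\B T_m,\cH)\times\Map(\cH,\cY)\simeq H_\Dol(X,\cY).
\end{align*}
The first step is Theorem~\ref{t:local} with Corollary~\ref{c:hull}. The second is Corollary~\ref{c:transport}. The third is Corollary~\ref{c:hull} with Proposition~\ref{p:dolbeault}. Each step is natural in $\cY$. The maps from $\Map(X,\cY)$ factor through the term of the final object $\cH=\B T_0$, so they are preserved. Both sides commute with filtered unions of open substacks because $X$ is quasi-compact. This proves (1).

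A morphism of pairs with underlying map $f$ induces a map $L'\to f^*L$, equivariant for $T'\to f^*T$. After enlarging $(T_0,L_0)$, it restricts to the chosen lattices and subtorsors. We obtain maps $\cX'^t_m\to\cX^t_m$ over $\B T'_0\to\B T_0$, and a pullback functor $\cE\to\cE'$. All equivalences above are given by composition or restriction, so they commute with these maps. For $f=\mathrm{id}$, this shows that $\mathrm S_{\mathbb X,\gamma}$ is independent of $(T_0,L_0)$. The compatible choices for a finite chain of morphisms form a filtered poset, which gives the compatibility with composition.
\end{proof}

\subsection{Paths and exponentials}
For $a\in K$, the equation $\log y=at$ with $|y-1|<1$ defines a $\mu_{p^\infty}$-torsor over $\D$, which is a union of finite \'etale covers. Transport of $y=1$ along $\gamma$ defines a homomorphism $\Exp_\gamma\colon K\to1+\mathfrak m_K$ that splits $\log$. It agrees with $\exp$ on the disc of convergence $\mathfrak c\subseteq K$.

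\begin{Proposition}\label{p:comparison}
\begin{enumerate}
\item Every homomorphism $K\to1+\mathfrak m_K$ that splits $\log$ and agrees with $\exp$ on $\mathfrak c$ is of the form $\Exp_\gamma$.
\item For a Higgs bundle $(E,\theta)$, the pro-\'etale vector bundle $\mathrm S_{\mathbb X,\gamma}^{-1}(E,\theta)$ is isomorphic to the bundle $\mathrm S^{-1}_{\mathbb X,\Exp_\gamma}(E,\theta)$ of \cite[Thm.~5.1]{Heu}.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1) These splittings form a torsor under $\mathrm{Hom}(K/\mathfrak c,\mu_{p^\infty})$. The map $K/\mathfrak c\to H^1_\et(\D,\mu_{p^\infty})$ is injective, because $\exp(at)$ converges on $\D$ only for $a\in\mathfrak c$. By Pontryagin duality, $\pi_1(\D)$ surjects onto $\mathrm{Hom}(K/\mathfrak c,\mu_{p^\infty})$.

(2) Let $B_\theta\subseteq\underline{\mathrm{End}}(E)$ be the algebra generated by $\theta$, and let $f\colon X'\to X$ be the associated spectral cover. For large $m$, put
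\[H=\{(g,v)\in f_*\G_m\times T_0\mid g^{p^m}=\exp(p^m\theta(v))\}.\]
This is an extension of $T_0$ by $f_*\mu_{p^m}$, so $\B H\in\cE$. The action of $H$ on $E$ factors $(E,\theta)$ as $\B T_m\to\B H\to\B\GL_r$. Proposition~\ref{p:base-change} extends the first map to $\cX^t_{m'}\times_\D\D'$ for some $m'$ and $\D'$. This gives a pro-\'etale $H$-torsor on $X\times\D'$ that lifts $t_*L_0$ and is trivial at $\tilde0$. Let $\mathcal L$ be the associated invertible $B_\theta\otimes\wh\O$-module. By construction,
\[\mathrm S^{-1}_{\mathbb X,\gamma}(E,\theta)=E\otimes_{B_\theta}\mathcal L|_{X\times\{\tilde1\}}.\]

The module $\mathcal L^{p^m}$ is the pushout of $t_*L_0$ along $\exp(p^m\theta)$. So $\mathcal L$ defines a map from $\D'$ to the $p$-divisible rigid group $G=\mathcal P^0_{\mathbb X}$ of \cite[Thm.~3.2]{Heu}. It sends $\tilde0$ to $0$, and its logarithm is $t\tau$, where $\tau\in\Lie G$ is the tautological section. By Fargues \cite{Far}, $\log_G$ is the pullback along a linear map of a product of copies of the logarithm of $\G_m$. The exponential of $G$ in \cite[Thm.~6.12]{HWZ} is functorial, so it is given by $\Exp_\gamma$ on these factors. Hence $\tilde1$ maps to $\Exp_G(\tau)$. By \cite[Thm.~3.22]{Heu}, this is the class of the module by which Heuer twists $E$.
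\end{proof}

\subsection{The cohomological comparison}
\begin{proof}[Proof of Corollary~\ref{c:intro}]
We use that both sides of Theorem~\ref{t:main} preserve finite limits in $\cY$.

(1) By To\"en--Vaqui\'e \cite{TVa}, the stacks of finite chains of morphisms of perfect complexes are filtered unions of open Artin substacks of finite type. They form a symmetric monoidal category object. Theorem~\ref{t:main} therefore gives a symmetric monoidal equivalence of stable $\infty$-categories. It preserves vector bundles, which form an open substack. It preserves cohomology, which is the mapping spectrum from the unit.

(2) Apply the theorem to the commutative group stack $\B^nA\to X_0$, and take fibres over the given point of $\Map(X,X_0)$. To compute the Dolbeault side, let $\mathfrak a^k$ be the augmentation ideal of $\O(\wh T^k)$. The logarithm gives $A(\wh T^\bullet)=A\oplus(\Lie A\otimes\mathfrak a^\bullet)$. By d\'ecalage, $\mathfrak a^\bullet\simeq\bigoplus_{j\geq1}\Omega^j_X(-j)[-j]$.

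(3) Let $R$ be a connective Artinian local dg algebra over $K$. Deformations over $R$ are given by cohomology with coefficients in $\cY_R\colon A\mapsto\cY(A\otimes_KR)$. The algebra $R$ is an iterated square-zero extension of $K$. So $\cY_R$ is a finite limit of copies of $\cY$ and of its shifted tangent stacks, hence an Artin stack of finite type. Apply the theorem to the functor $R\mapsto\cY_R$.
\end{proof}

\end{document}
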